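\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\St}{\mathrm{St}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\bg}{\mathbf g}
\begin{document}
\title{On Ekedahl invariants and Morava $K$-theory\\ of finite groups}
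\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite group, and $\{BG\}$ the class of its classifying stack in
the Grothendieck ring of complex stacks. The {\it Ekedahl invariants\/}
$e_i(G)$ are the virtual integral cohomology groups of $\{BG\}$. Ekedahl
identified $e_2(G)$ with the Bogomolov multiplier. We identify all of them, in
terms of the integral Morava $K$-theories $K_n$ of the topological space $BG$.
For each prime $p$ we show:
\smallskip

\noindent{\bf(a)} The $p$-part of $e_i(G)$ is an explicit alternating sum of
the groups $K_n^j(BG)$, for any $n$ beyond an explicit bound.
\smallskip

\noindent{\bf(b)} Conversely, the even and odd parts of $K_n^*(BG)$ are sums,
over commuting $n$-tuples of $p$-elements, of regularized sums of Ekedahl
invariants of centralizers.
\smallskip

\noindent{\bf(c)} If $G$ is a $p$-group and $i\ge 3$, then $e_i(G)$ is the
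$p$-adic limit as $n\to\infty$ of $[K_n^{-i}(BG)]-[K_n^{2-i}(BG)]$.
\smallskip

It follows that $BG$ has even Morava $K$-theory at all heights exactly when the
centralizers of the abelian $p$-subgroups of $G$ have trivial Ekedahl
invariants at $p$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

Ekedahl \cite{Eke1,Eke2} attached to a finite group $G$ a sequence of virtual
abelian groups $e_0(G),e_1(G),\ldots,$ by extending integral cohomology from
smooth projective varieties to the Grothendieck ring of stacks, and evaluating
on $\{BG\}$. He found that $e_0(G)=[\Z]$ and $e_1(G)=0$, and that $e_2(G)$ is
the dual of the Bogomolov multiplier, which consists of the classes in
$H^2(G,\C^*)$ vanishing on every abelian subgroup. So the best known
obstruction to Noether's problem is also an obstruction to $\{BG\}=1$.

This raises the problem of what $e_i(G)$ is for $i>2$. The definition computes
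it by resolving singularities, and we know of no earlier description in terms
of $G$ or the homotopy type of $BG$. Martino \cite{Mart} showed that the higher
invariants vanish for finite subgroups of $\mathrm{GL}_3(\C)$ and for the
Heisenberg group of order $125$. Scavia \cite{Scav} used a different invariant
to find $G$ with $e_2(G)=0$ and $\{BG\}\ne1$, and Totaro \cite{Tota} studied
parallel questions for the motive of $BG$. Here we solve the problem for all
$G$ and $i$.

The answer involves Morava $K$-theory. Fix a prime $p$. Hopkins, Kuhn and
Ravenel \cite{HKR} proved that the Euler characteristic of $K(n)^*(BG)$ counts
conjugacy classes of commuting $n$-tuples of $p$-power order in $G$, and showed
for many $G$ that $K(n)^*(BG)$ lies in even degrees. Kriz \cite{Kriz} showed
that this can fail. Odd classes correspond to torsion in the integral theory
$K_n^*(BG)$, which the character theory of \cite{HKR} does not see. We will
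show that this torsion is governed by the Ekedahl invariants, and determines
them.

Write $e_i(G)_p$ for $e_i(G)\otimes\Z_p$, put $H_G(t)=\sum_ie_i(G)_p\,t^{-i}$,
and suppose $G$ has a faithful representation of dimension $N\ge1$. Our first
theorem, Theorem \ref{thmA}, says that if $m>i/2$ is divisible by $1,\ldots,N$
and $p^n\ge mN+2$, then
\[
e_i(G)_p=\sum_{j=0}^N(-1)^j\binom Nj\bigl[K_n^{2mj-i}(BG)\bigr].
\]
Thus $e_i(G)_p$ depends only on the $p$-complete stable homotopy type of $BG$,
and vanishes for all $i>0$ if $BG$ has even Morava $K$-theory.

Theorem \ref{thmB} goes in the other direction. The series $H_G(t)$ is a
rational function with no pole at $t=\pm1$, and for $p^n\ge\binom N2+2$ we have
\[
\sum_{j\bmod 2p^n-2}(\pm1)^j\bigl[K_n^j(BG)\bigr]
=\sum_{[g_1,\ldots,g_n]}H_{C_G(g_1,\ldots,g_n)}(\pm1),
\]
summed over the same tuples as in \cite{HKR}. Taking ranks gives back the count
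in \cite{HKR}. We call this a chromatic McKay correspondence, as it resembles
the sum over conjugacy classes in \cite{DeLo}. Together the two theorems
characterize the groups with even Morava $K$-theory, in Corollary \ref{corB}.

For $p$-groups, Theorem \ref{thmC} is more precise. It recovers each group
$K_n^j(BG)$, for large $n$, from Ekedahl invariants, and gives the $p$-adic
limit formula in part (c) of the abstract.

To prove these we replace $BG$ by the quotient stack of a flag variety, a
device of Quillen \cite{Quil} also used in \cite{HKR}. Bergh's
destackification theorem \cite{Berg} joins this stack to a smooth projective
variety by blow-ups and root constructions; Bergh, Lunts and Schn\"urer
\cite{BLS} study derived categories of stacks in the same way. A blow-up
changes the motivic class and the Morava $K$-theory by the same rule. A root
construction leaves the motivic class alone, and what it adds to the Morava
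$K$-theory is the same in degrees $j$ and $j+2$. So the two agree once we take
differences between degrees.

Section \ref{s2} collects the material we use, and \S\ref{s3} makes this
comparison for orbifolds. Sections \ref{s4}--\ref{s6} each state and prove one
of the three theorems.
\medskip

\noindent{\bf Conventions.} Varieties and stacks are of finite type over $\C$,
and stacks have affine stabilizers. The prime $p$ is fixed, $n\ge1$, and
$q=p^n$. We write $BG$ for both the classifying stack and the classifying
space.

\section{Background material}
\label{s2}

We take \S\ref{s21} from Ekedahl \cite{Eke1,Eke2}. Section \ref{s22} is
standard topology, and \S\ref{s23} puts the theorem of Bergh \cite{Berg} in the
form we need.

\subsection{Ekedahl invariants}
\label{s21}

The {\it Grothendieck ring of stacks\/} $K_0(\St)$ is generated by classes
$\{\cX\}$, subject to $\{\cX\}=\{\cZ\}+\{\cX\setminus\cZ\}$ for closed
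$\cZ\subseteq\cX$, and $\{\mathcal E\}=\bL^c\{\cX\}$ for a vector bundle
$\mathcal E\to\cX$ of rank $c$, where $\bL=\{\mathbb A^1\}$. It is obtained
from the Grothendieck ring of varieties by inverting $\bL$ and all $\bL^j-1$
\cite[Th.~1.2]{Eke1}. A $\bG_m$-torsor over $\cX$ has class $(\bL-1)\{\cX\}$,
and hence $\{\bP(\mathcal E)\}=(1+\bL+\cdots+\bL^{c-1})\{\cX\}$.

\begin{dfn}
Let $A$ be the Grothendieck group of finitely generated $\Z_p$-modules under
direct sum. It is free on $[\Z_p]$ and $[\Z/p^a]$ for $a\ge1$, so a module is
determined up to isomorphism by its class. Ekedahl \cite[\S3]{Eke1} constructs
an additive map which, after tensoring with $\Z_p$, has the form
$H:K_0(\St)\to A((t^{-1}))$, with
\[
H(\bL\xi)=t^2H(\xi)\qquad\text{and}\qquad
H(\{X\})=\sum\nolimits_j[H^j(X;\Z_p)]\,t^j
\]
for smooth projective $X$. We abbreviate $H(\{\cX\})$ to $H(\cX)$, and put
\[
H_G(t)=H(BG)=\sum\nolimits_ie_i(G)_p\,t^{-i}.
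\]
The {\it Ekedahl invariant\/} $e_i(G)$ is defined in the same way with $\Z$ in
place of $\Z_p$. Knowing it is the same as knowing $e_i(G)_p$ for all $p$.
\end{dfn}

\begin{thm}[Ekedahl {\cite[Th.~5.1]{Eke2}}]
\label{ekthm}
We have $e_i(G)=0$ for $i<0$ and $e_0(G)=[\Z]$. For $i>0$, $e_i(G)$ is an
integer combination of classes of finite groups.
\end{thm}

\subsection{Integral Morava $K$-theory}
\label{s22}

\begin{dfn}
Choose polynomial generators $x_j$ of $\pi_*MU_{(p)}$ of degree $2j$, with
$x_{p^a-1}=v_a$. Kill all $x_j$ with $j\ne q-1$, invert $v_n$ as in
\cite[Ch.~V]{EKMM}, and complete at $p$. The result is an $MU$-module spectrum
$K=K_n$, {\it integral Morava $K$-theory}, with
\[
K^*(\mathrm{pt})=\Z_p[v_n^{\pm1}],\qquad \deg v_n=-(2q-2).
\]
Its reduction $K/p$ is the usual theory $K(n)$. The formal group law over
$K^*(\mathrm{pt})$ has height $n$ modulo $p$. We use only the $MU$-module
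structure of $K$, so $p=2$ needs no special treatment.

If every $K^j(Y)$ is finitely generated over $\Z_p$, we put
\[
P(Y)=\sum_{j\bmod 2q-2}[K^j(Y)]\,t^j\in A[t]/(t^{2q-2}-1).
\]
\end{dfn}

For such $Y$, the exact sequences $0\to K^j(Y)/p\to K(n)^j(Y)\to
K^{j+1}(Y)[p]\to0$ show that
\begin{equation}
\label{even}
K(n)^{\odd}(Y)=0\iff K^*(Y)\text{ is torsion-free and lies in even degrees.}
\end{equation}

\begin{ex}
\label{exvar}
Let $X$ be a smooth projective variety with $\dim X\le q-2$. The
Atiyah--Hirzebruch spectral sequence for $K^*(X)$ has no room for
differentials, and has at most one nonzero term in each total degree. So $P(X)$
is the reduction of $H(X)$ modulo $t^{2q-2}-1$.
\end{ex}

\begin{ex}
\label{excyc}
Let $r=p^ar'$ with $p\nmid r'$, and $Q=q^a$. The Gysin sequence of
$B\mu_r\to\C\bP^\infty$ gives $K^*(B\mu_r)=K^*(\mathrm{pt})[[x]]/([r](x))$.
Modulo $p$ the series $[r](x)$ is a unit times $x^Q$. By Weierstrass
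preparation $K^*(B\mu_r)$ is free over $K^*(\mathrm{pt})$ on
$1,x,\ldots,x^{Q-1}$. By Nakayama's lemma it is also free on
$1,x,\ldots,x^{Q-2},[r](x)/x$.
\end{ex}

We use the Leray--Hirsch theorem in the following form. Let $\pi:Y\to B$ be a
fibration and $u_1,\ldots,u_b\in MU^*(Y)$ be homogeneous. If
$(a_j)\mapsto\sum u_j\pi^*a_j$ is an isomorphism
$K^*(B)^{\oplus b}\to K^*(Y)$ when $B$ is replaced by any of its points, then
it is an isomorphism. Indeed, both sides are additive cohomology theories on
CW complexes over $B$, so one can induct over cells.

The stacks to which we apply $K$ are quotients $[M/\Gamma]$, with $M$ smooth
and separated and $\Gamma$ a finite group or a torus. We set
$K^*([M/\Gamma])=K^*(M\times_\Gamma E\Gamma)$, which does not depend on the
presentation. We may replace $\Gamma$ by its maximal compact subgroup, so
tubular neighbourhoods and Thom isomorphisms are available.

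\subsection{Root constructions and destackification}
\label{s23}

\begin{dfn}
\label{defmod}
Let $\cX$ be a smooth Deligne--Mumford stack. We consider four kinds of {\it
modification\/} $\pi:\cX'\to\cX$, each with a {\it centre\/} $\cZ$ and a {\it
size\/} $b$.
\begin{itemize}
\item[(i)] The projectivization of a vector bundle of rank $c\ge1$. Here
$\cZ=\cX$ and $b=c$.
\item[(ii)] The blow-up of a smooth closed substack $\cZ$ of codimension
$c\ge1$. Here $b=c$.
\item[(iii)] The gerbe of $r^{\rm th}$ roots of a line bundle $L$, that is, the
quotient of the $\bG_m$-torsor of $L$ by $\bG_m$ acting with weight $r$. Here
$\cZ=\cX$, and $b=Q$ as in Example \ref{excyc}.
\item[(iv)] The $r^{\rm th}$ root stack along a smooth divisor $\cZ$. Again
$b=Q$.
\end{itemize}
In (ii) and (iv), $\pi$ is an isomorphism over $\cX\setminus\cZ$, and the
reduced preimage $\cZ'$ of $\cZ$ is a smooth divisor. The map $\cZ'\to\cZ$ is
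the modification of kind (i) or (iii), respectively, defined by the normal
bundle of $\cZ$.
\end{dfn}

\begin{thm}[Bergh {\cite[Th.~1.2]{Berg}}]
\label{bergh}
Let $\cX$ be a smooth separated Deligne--Mumford stack whose stabilizers are
abelian and generically trivial. There is a sequence
$\cX_l\to\cdots\to\cX_0=\cX$ of modifications of kinds {\rm(ii)} and {\rm(iv)}
such that the coarse space $X$ of $\cX_l$ is smooth, and $\cX_l\to X$ is a root
stack along the components of a simple normal crossings divisor. In particular
$\cX_l\to X$ is a composition of modifications of kind {\rm(iv)}.
\end{thm}

\begin{dfn}
An {\it admissible orbifold\/} is a smooth proper Deligne--Mumford stack $\cX$
with projective coarse space, which carries line bundles $L_1,\ldots,L_s$ such
that each stabilizer acts faithfully on the fibre of $\bigoplus L_j$. Then
$\cX=[E/T]$, where $T=\bG_m^s$, and the $T$-torsor $E$ of the $L_j$ is an
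algebraic space.
\end{dfn}

Modifications of admissible orbifolds are admissible. In (i) and (ii) we pull
back the $L_j$, and the map of coarse spaces is projective. In (iii) and (iv)
we add the tautological root to the list, and the coarse space is unchanged. A
smooth stack with a finite representable map to an admissible orbifold is also
admissible. This applies to the centres.

\begin{lem}
\label{induct}
Consider a property of admissible orbifolds of dimension at most $d$. Suppose
it holds for smooth projective varieties, is preserved by disjoint unions, and
passes from $\cX$ to $\cX'$ for modifications of kind {\rm(iii)}. Suppose also
that for kinds {\rm(ii)} and {\rm(iv)}, if it holds for $\cZ$, then it holds
for $\cX$ if and only if it holds for $\cX'$. Then it always holds.
\end{lem}

\begin{proof}
Induct on dimension, and let $\cX=[E/T]$ be connected. Only finitely many
subgroups of $T$ occur as stabilizers, and their fixed loci are closed. So the
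generic stabilizer $T_0$ acts trivially on $E$, and
$\overline\cX=[E/(T/T_0)]$ is admissible with trivial generic stabilizer. In
suitable coordinates $T\to T/T_0$ is $(z_j)\mapsto(z_j^{r_j})$, so
$\cX\to\overline\cX$ is a composition of modifications of kind (iii). Theorem
\ref{bergh} joins $\overline\cX$ to a smooth projective variety by
modifications of kinds (ii) and (iv), whose centres have smaller dimension.
\end{proof}

\section{Morava $K$-theory of orbifolds}
\label{s3}

We first compute the effect of a modification on $K^*(\cX)$ and on $\{\cX\}$.

\begin{prop}
\label{propmod}
For each modification in Definition {\rm\ref{defmod}} there is an isomorphism
of graded $\Z_p$-modules
\begin{equation}
\label{Kmod}
K^*(\cX')\cong K^*(\cX)\oplus\bigoplus\nolimits_{j=1}^{b-1}K^{*-2j}(\cZ).
\end{equation}
In $K_0(\St)$ we have
\begin{equation}
\label{Lmod}
\{\cX'\}=\begin{cases}
\{\cX\}+(\bL+\cdots+\bL^{b-1})\{\cZ\}&\text{in kinds {\rm(i)} and {\rm(ii)},}\\
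\{\cX\}&\text{in kinds {\rm(iii)} and {\rm(iv)}.}\end{cases}
\end{equation}
\end{prop}

\begin{proof}
We have seen \eqref{Lmod} in kind (i). In kind (iii), the $\bG_m$-torsor of $L$
is a $\bG_m$-torsor over both $\cX$ and $\cX'$, and $\bL-1$ is invertible.
Kinds (ii) and (iv) follow by cutting out $\cZ$.

In kinds (i) and (iii), $\pi$ is a fibration with fibre $\bP^{c-1}$ or
$B\mu_r$. Let $x\in MU^2(\cX')$ be the first Chern class of the tautological
line bundle. Then \eqref{Kmod} is Leray--Hirsch for $1,x,\ldots,x^{b-1}$, using
Example \ref{excyc}.

In kinds (ii) and (iv), put $\cU=\cX\setminus\cZ=\cX'\setminus\cZ'$. Let
$\tau\in MU^*(\cX,\cU)$ and $\tau'\in MU^2(\cX',\cU)$ be the Thom classes, and
$x$ the first Chern class of the normal bundle of $\cZ'$. Then
$\pi^*\tau=\tau'u$ for a unique $u\in MU^*(\cZ')$. Under the Thom isomorphisms,
\begin{equation}
\label{rel}
\pi^*:K^*(\cX,\cU)\longrightarrow K^*(\cX',\cU)
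\end{equation}
becomes the map $K^*(\cZ)\to K^*(\cZ')$ sending $a\mapsto u\,\pi^*a$.

The restriction of $u$ to a fibre of $\cZ'\to\cZ$ can be computed on a disc
transverse to $\cZ$. In kind (ii) it lies in
$MU^{2c-2}(\bP^{c-1})=\Z x^{c-1}$, and is $\pm x^{c-1}$ since the blow-up of
the disc has degree one. In kind (iv) the local model is $[\C/\mu_r]\to\C$,
$z\mapsto z^r$. This is pulled back from the $r^{\rm th}$ power map
$\cO(1)\to\cO(r)$ over $\C\bP^\infty$, where restriction to the zero section
gives $xu=[r](x)$. So $u$ restricts to $[r](x)/x$.

In both cases Leray--Hirsch applies to $\cZ'\to\cZ$ with the classes
$1,x,\ldots,x^{b-2},u$. Therefore \eqref{rel} is split injective, with cokernel
$\bigoplus_{j=1}^{b-1}K^{*-2j}(\cZ)$. The long exact sequences of the two pairs
share the terms $K^*(\cU)$, so they combine into a long exact sequence
\[
\cdots\to K^*(\cX,\cU)\to K^*(\cX',\cU)\oplus K^*(\cX)\to K^*(\cX')\to\cdots.
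\]
Its first map is injective, so $K^*(\cX')$ is the pushout of \eqref{rel} along
$K^*(\cX,\cU)\to K^*(\cX)$. This gives \eqref{Kmod}.
\end{proof}

\begin{prop}
\label{compare}
Let $\cX$ be an admissible orbifold.
\smallskip

\noindent{\bf(a)} $H(\cX)$ is a polynomial in $t$ of degree at most $2\dim\cX$.
\smallskip

\noindent{\bf(b)} If $\dim\cX\le q-2$, then each $K^j(\cX)$ is finitely
generated, and
\begin{equation}
\label{eqcompare}
(1-t^2)P(\cX)\equiv(1-t^2)H(\cX)\pmod{t^{2q-2}-1}.
\end{equation}
\end{prop}

\begin{proof}
We apply Lemma \ref{induct}. Part (a) follows from \eqref{Lmod}, and finite
generation from \eqref{Kmod}. Example \ref{exvar} gives \eqref{eqcompare} for
varieties. In kind (ii), $P$ and $H$ change by $t^2+\cdots+t^{2b-2}$ times
$P(\cZ)$ and $H(\cZ)$, respectively. In kinds (iii) and (iv), $H$ is unchanged,
and $(1-t^2)P$ changes by
\[
(1-t^2)(t^2+\cdots+t^{2Q-2})P(\cZ)=(t^2-t^{2Q})P(\cZ).
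\]
This is zero, as $Q$ is a power of $q$, so that $2q-2$ divides $2Q-2$.
\end{proof}

\section{Ekedahl invariants from Morava $K$-theory}
\label{s4}

In this section and the next, $G$ is a finite group with a faithful complex
representation $V$ of dimension $N\ge1$, and
\[
\Phi(t)=\prod\nolimits_{j=1}^N(1+t^2+\cdots+t^{2j-2}).
\]

\subsection{The formula, and applications}

\begin{thm}
\label{thmA}
{\bf(a)} $\Phi(t)H_G(t)$ is a polynomial in $t$ of degree at most $N(N-1)$. If
$q\ge\binom N2+2$, then each $K^j(BG)$ is finitely generated, and
\begin{equation}
\label{eqA1}
(1-t^2)\Phi(t)P(BG)\equiv(1-t^2)\Phi(t)H_G(t)\pmod{t^{2q-2}-1}.
\end{equation}

\noindent{\bf(b)} Let $m\ge1$ be divisible by $1,\ldots,N$, and suppose
$p^n\ge mN+2$. Then for $0\le i<2m$ we have
\begin{equation}
\label{eqA2}
e_i(G)_p=\sum_{j=0}^N(-1)^j\binom Nj\bigl[K_n^{2mj-i}(BG)\bigr]\quad\text{in }A.
\end{equation}
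\end{thm}

As $m$ may be taken arbitrarily large, \eqref{eqA2} covers every $i$. Given
finitely many groups we can use the same $N,m,n$ for all of them, so we deduce:

\begin{cor}
The invariants $e_i(G)_p$ depend only on the $p$-completion of the spectrum
$\Sigma^\infty BG_+$. More generally, an equivalence
$\bigvee_a\Sigma^\infty(BG_a)_+\simeq\bigvee_b\Sigma^\infty(BG'_b)_+$ of finite
wedges after $p$-completion implies
$\sum_ae_i(G_a)_p=\sum_be_i(G'_b)_p$ for all $i$.
\end{cor}

\begin{cor}
\label{corA}
If $K(n)^{\odd}(BG)=0$ for one $n$ with $p^n\ge\binom N2+3$, then $e_i(G)_p=0$
for all $i>0$.
\end{cor}

\begin{proof}
By \eqref{even} the coefficients of $P(BG)$ are multiples of $[\Z_p]$. The
right hand side of \eqref{eqA1} is a polynomial of degree less than $2q-2$, so
its coefficients are multiples of $[\Z_p]$, and hence so are those of $H_G(t)$.
Now use Theorem \ref{ekthm}.
\end{proof}

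\begin{ex}
Tanabe \cite{Tana} proves evenness for finite Chevalley groups in
characteristic other than $p$, when the corresponding complex group has no
$p$-torsion in its cohomology. So if $p$ is odd and $\ell$ is a prime power
prime to $p$, then $e_i(\mathrm{SL}_k(\F_\ell))_p$ and
$e_i(\mathrm{Sp}_{2k}(\F_\ell))_p$ vanish for all $i>0$ and all $k$.
\end{ex}

\subsection{Proof of Theorem \ref{thmA}}
\label{s42}

Let $\mathrm{Fl}(V)$ be the variety of complete flags in $V$, and
$\cF=[\mathrm{Fl}(V)/G]$. An element of $G$ which fixes a flag and acts
trivially on its successive quotients is unipotent of finite order, and so is
trivial. Thus the tautological line bundles make $\cF$ an admissible orbifold,
of dimension $\binom N2$.

The map $\cF\to BG$ is a tower of modifications of kind (i), with sizes
$N,N-1,\ldots,1$. By Proposition \ref{propmod}, $K^*(BG)$ is a summand of
$K^*(\cF)$, and
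\begin{equation}
\label{flag}
H(\cF)=\Phi(t)H_G(t),\qquad P(\cF)=\Phi(t)P(BG).
\end{equation}
So (a) is Proposition \ref{compare} for $\cF$.

For (b), note that $m\ge N$, so (a) applies. Each of $t^2-1,\ldots,t^{2N}-1$
divides $t^{2m}-1$, so $(1-t^2)\Phi(t)$ divides $(t^{2m}-1)^N$ in $\Z[t]$.
Hence $R(t)=(t^{2m}-1)^NH_G(t)$ is a polynomial of degree at most $2mN<2q-2$,
and
\[
R(t)\equiv(t^{2m}-1)^NP(BG)\pmod{t^{2q-2}-1}.
\]
Compare coefficients of $t^{2mN-i}$. On the left we get
$\sum_j(-1)^j\binom Nje_{i-2mj}(G)_p$, which is $e_i(G)_p$ since $i<2m$. On the
right we get the sum in \eqref{eqA2}. \qed

\section{A chromatic McKay correspondence}
\label{s5}

The factor $1-t^2$ in \eqref{eqA1} discards the values of $P(BG)$ at $t=\pm1$.
We now find them.

\subsection{The correspondence, and a criterion for evenness}

Let $G_{n,p}$ be the set of $n$-tuples $\bg=(g_1,\ldots,g_n)$ of commuting
elements of $p$-power order in $G$, and $C(\bg)$ the centralizer of $\bg$. As
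$V$ is faithful for $C(\bg)$ and $\Phi(\pm1)=N!$, Theorem \ref{thmA}(a) shows
that $H_{C(\bg)}(t)$ is a rational function with well-defined values
$H_{C(\bg)}(\pm1)\in A\otimes\Q$.

\begin{thm}
\label{thmB}
If $p^n\ge\binom N2+2$, then for $\epsilon=\pm1$ we have
\begin{equation}
\label{eqB}
\sum_{j\bmod 2q-2}\epsilon^j\bigl[K_n^j(BG)\bigr]
=\sum_{[\bg]\in G_{n,p}/G}H_{C(\bg)}(\epsilon)\quad\text{in }A\otimes\Q.
\end{equation}
\end{thm}

\begin{cor}
\label{corB}
Let $C$ range over the centralizers of the abelian $p$-subgroups of $G$,
including the trivial subgroup. The following are equivalent:
\begin{itemize}
\item[{\bf(i)}] $K(n)^{\odd}(BG)=0$ for all $n\ge1$.
\item[{\bf(ii)}] For some $n$ with $p^n\ge\binom N2+3$, we have
$K(n)^{\odd}(BC)=0$ for all $C$.
\item[{\bf(iii)}] $e_i(C)_p=0$ for all $i>0$ and all $C$.
\end{itemize}
\end{cor}

\begin{proof}
Evenness of $K(n)^*(BG)$ is equivalent to the Morava $E$-theory $E_n^*(BG)$
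being free and even \cite[Prop.~3.5]{Stri}. Barthel and Stapleton \cite{BaSt}
show that if this holds for $G$ at all heights, then it holds at all heights
for the centralizer of any commuting tuple of $p$-power order. So (i) implies
(ii). Corollary \ref{corA} shows that (ii) implies (iii).

Assume (iii). Then $H_{C(\bg)}(t)=[\Z_p]$ for all $\bg$. Adding and subtracting
the two equations \eqref{eqB} shows that $K_n^*(BG)$ is torsion-free and even
for all large $n$. By \eqref{even}, $K(n)^*(BG)$ is even for these $n$.
Ravenel, Wilson and Yagita \cite[Th.~1.2]{RWY} prove that for a space of finite
type, evenness at infinitely many heights implies evenness at all heights
$n\ge1$. This gives (i).
\end{proof}

\begin{rem}
Condition (iii) concerns only the cohomology of $\{BC\}$. We do not prove that
it implies $\{BC\}=1$, or that the unramified cohomology of $\C(V)^C$ vanishes.
\end{rem}

\subsection{Proof of Theorem \ref{thmB}}

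For a smooth separated Deligne--Mumford stack $\cX$, let $\Lambda\cX$ be the
stack of points of $\cX$ with $n$ commuting automorphisms of $p$-power order.
It is open and closed in the $n$-fold inertia stack, so it is smooth, and
finite and representable over $\cX$. If $\cX$ is admissible then so is
$\Lambda\cX$, and $H$ of each of its components is a polynomial. Also
$\Lambda BG=\coprod_{[\bg]}BC(\bg)$.

We claim that for each modification of an admissible orbifold,
\begin{equation}
\label{inertia}
H(\Lambda\cX')\equiv H(\Lambda\cX)+(b-1)H(\Lambda\cZ)\pmod{t^2-1}.
\end{equation}
In kind (i), over a component $\mathcal Y$ of $\Lambda\cX$ the vector bundle
splits into simultaneous eigenbundles of the $n$ automorphisms. The part of
$\Lambda\cX'$ over $\mathcal Y$ is the disjoint union of their
projectivizations. Its class is $f(\bL)\{\mathcal Y\}$ for a polynomial $f$
with $f(1)=c$, which gives \eqref{inertia}.

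In kind (iii), let $g$ be an automorphism of $p$-power order, acting on $L$ by
$\chi(g)$. Its lifts of $p$-power order to $\cX'$ correspond to the roots of
unity $z$ of $p$-power order with $z^r=\chi(g)$. There are $p^a$ of these, and
lifts of commuting automorphisms commute. The $z$ are locally constant on
$\Lambda\cX'$, so the part of $\Lambda\cX'$ over $\mathcal Y$ consists of
$p^{an}=Q$ copies of the gerbe of $r^{\rm th}$ roots of $L\vert_{\mathcal Y}$.
By \eqref{Lmod}, $\{\Lambda\cX'\}=Q\{\Lambda\cX\}$, as required. Kinds (ii) and
(iv) follow, since
$\{\Lambda\cX'\}=\{\Lambda\cX\}-\{\Lambda\cZ\}+\{\Lambda\cZ'\}$.

By \eqref{Kmod}, $P$ satisfies the same rule \eqref{inertia} modulo $t^2-1$.
For a variety $X$ we have $\Lambda X=X$. So Example \ref{exvar} and Lemma
\ref{induct} give
\begin{equation}
\label{mckay}
P(\cX)\equiv H(\Lambda\cX)\pmod{t^2-1}
\end{equation}
for every admissible $\cX$ with $\dim\cX\le q-2$.

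Take $\cX=\cF$ as in \S\ref{s42}. Applying the description in kind (i) to each
step of the tower $\cF\to BG$ gives
$\{\Lambda\cF\}=\sum_{[\bg]}f_\bg(\bL)\{BC(\bg)\}$, for polynomials $f_\bg$
with $f_\bg(1)=N!$. So at $t=\epsilon$, the right hand side of \eqref{mckay} is
$N!$ times that of \eqref{eqB}. By \eqref{flag} the same holds for the left
hand sides. \qed

\section{The case of $p$-groups}
\label{s6}

The factor $\Phi(t)$ also vanishes at some $(2q-2)^{\rm th}$ roots of unity.
For $p$-groups we can replace it by a factor which does not.

\begin{thm}
\label{thmC}
Let $G$ be a finite $p$-group.
\smallskip

\noindent{\bf(a)} For all large $n$, if $\zeta\in\C$ satisfies
$\zeta^{2q-2}=1$ and $\zeta\ne\pm1$, then $H_G(t)$ has no pole at $\zeta$, and
\[
\sum_{j\bmod 2q-2}\zeta^j\bigl[K_n^j(BG)\bigr]=H_G(\zeta)
\quad\text{in }A\otimes\C.
\]

\noindent{\bf(b)} For $i\ge3$ we have
\[
e_i(G)_p=\lim_{n\to\infty}
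\Bigl(\bigl[K_n^{-i}(BG)\bigr]-\bigl[K_n^{2-i}(BG)\bigr]\Bigr),
\]
where the coefficient of each basis element of $A$ converges $p$-adically.
\end{thm}

Part (a) and Theorem \ref{thmB} give the value of $P(BG)$ at every
$(2q-2)^{\rm th}$ root of unity. By Fourier inversion they determine each
module $K_n^j(BG)$.

\subsection{Wonderful models}

The next construction is due to De Concini and Procesi \cite{DCPr}. Its use to
make stabilizers abelian appears in Borisov and Gunnells \cite{BoGu}.

\begin{dfn}
Let $V$ be a nonzero representation of a finite group $\Gamma$. Let $\cB$ be
the set of subspaces $0\ne B\subsetneq V$ which are intersections of
eigenspaces of elements of $\Gamma$. Starting from $\bP(V)$, blow up the strict
transforms of the $\bP(B)$ with $\dim B=k$, for $k=1,2,\ldots$ in turn, and
call the result $W(V)$. By \cite{DCPr} the centres at each stage are smooth and
disjoint, and so the resulting divisors $D_B\subset W(V)$ with $\dim B$ fixed
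are disjoint. Also each projection $\bP(V)\dashrightarrow\bP(V/B)$ extends to a
morphism on $W(V)$. The divisor $D_k=\sum_{\dim B=k}D_B$ is $\Gamma$-invariant.
\end{dfn}

\begin{lem}
\label{wonder}
If $g\in\Gamma$ fixes $w\in W(V)$, and acts trivially on the fibres at $w$ of
$\cO(-1)$ and of every $\cO(D_k)$, then $g$ acts trivially on $V$.
\end{lem}

\begin{proof}
By disjointness, $g$ preserves each $D_B$ through $w$ and acts trivially on
$\cO(D_B)\vert_w$. Suppose $V^g\ne V$, so that $V^g\in\cB\cup\{0\}$. Let $L$ be
the pullback to $W(V)$ of the tautological line bundle on $\bP(V/V^g)$. The
natural map $\cO(-1)\to L$ is $g$-equivariant, and vanishes only along divisors
$D_B$. Hence $g$ acts trivially on $L\vert_w$. But $L\vert_w$ is a line in
$V/V^g$, where $g$ has no nonzero fixed vector.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Put $m=|G|$ and $S=1+t^2+\cdots+t^{2m-2}$. Consider stacks $\cX=[Y/\Gamma]$,
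with $\Gamma\subseteq G$ a subgroup and $Y$ a smooth projective
$\Gamma$-variety. Multiplying $Y$ by a flag variety as in \S\ref{s42} shows
that $P(\cX)$ is defined for large $n$. We claim that each such $\cX$ has the
following property:
\begin{itemize}
\item[$(*)$] For some $k\ge1$, $S^kH(\cX)$ is a polynomial in $t$, and for all
large $n$ we have $(1-t^2)S^kP(\cX)\equiv(1-t^2)S^kH(\cX)$ modulo
$t^{2q-2}-1$.
\end{itemize}

Induct on $|\Gamma|$. Let $V$ be an irreducible representation of $\Gamma$. The
stabilizer $\Gamma_B$ of each $B\in\cB$ is a proper subgroup. So
$[Y\times W(V)/\Gamma]$ is obtained from the projective bundle
$[Y\times\bP(V)/\Gamma]$ by blowing up centres $[Y_B/\Gamma_B]$ which satisfy
$(*)$. By Proposition \ref{propmod}, for both $I=P$ and $I=H$ we have
\[
I([Y\times W(V)/\Gamma])=S_V\,I([Y/\Gamma])
+\sum\nolimits_{B\in\cB/\Gamma}f_B\,I([Y_B/\Gamma_B]),
\]
with the same $f_B\in\Z[t]$, where $S_V=1+t^2+\cdots+t^{2\dim V-2}$. As
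$\dim V$ divides $m$, $S_V$ divides $S$. So $(*)$ for $[Y\times W(V)/\Gamma]$
implies $(*)$ for $[Y/\Gamma]$. Now let $V$ run over all irreducible
representations. By Lemma \ref{wonder}, $[Y\times\prod_VW(V)/\Gamma]$ is
admissible, and so satisfies $(*)$ by Proposition \ref{compare}. Removing the
factors $W(V)$ one at a time proves the claim.

Apply $(*)$ to $BG$. Since $m$ is prime to $q-1$, we have $S(\zeta)\ne0$
whenever $\zeta^{2q-2}=1$. This proves (a).

For (b), write $s=t^{-1}$ and $e_j=e_j(G)_p$, so that $H_G=\sum_{j\ge0}e_js^j$.
Put $S_1=(1-s^{2m})/(1-s^2)$. By $(*)$, $R=S_1^kH_G$ is a polynomial in $s$ of
degree at most $\deg S_1^k$. Hence there is a function $\tilde e$ on $\Z$,
polynomial on each residue class modulo $2m$, with $e_j=\tilde e(j)$ for all
$j\ge1$. Define $c_j$ by
\[
(1-s^2)^{1-k}H_G=\sum\nolimits_jc_js^j,
\]
so that $c_j=0$ for $j<0$. For large $j$ we have $c_j=\tilde c(j)$, where
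$\tilde c$ is also polynomial on each residue class modulo $2m$, and
\begin{equation}
\label{tilde}
\tilde e(j)=\sum_{a=0}^{k-1}(-1)^a\binom{k-1}a\tilde c(j-2a)
\quad\text{for all }j\in\Z.
\end{equation}

Take $n$ large, so that $m\mid q$ and $S_2=(1-s^{2q})/(1-s^{2m})$ is a
polynomial. Modulo $s^{2q-2}-1$ we have $(1-s^2)S_1S_2=1-s^{2q}\equiv1-s^2$.
So multiplying the congruence $(1-s^2)S_1^kP(BG)\equiv(1-s^2)R$ by $S_2^k$
gives
\[
(1-s^2)P(BG)\equiv(1-s^2)RS_2^k=(1-s^{2q})^k\sum\nolimits_jc_js^j.
\]
The right hand side is a polynomial of degree at most $2k(q-1)+2$. Collecting
the terms whose exponent is $i$ modulo $2q-2$, we get
\[
\bigl[K_n^{-i}(BG)\bigr]-\bigl[K_n^{2-i}(BG)\bigr]
=\sum_{a=0}^k\sum_{b=0}^k(-1)^b\binom kb\,c_{i-2a+2(a-b)q}.
\]
For large $n$ the terms with $a<b$ vanish. Those with $a=b$ add up to the
coefficient of $s^i$ in $(1-s^2)H_G$, which is $e_i-e_{i-2}$. If $a>b$, then
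$c_{i-2a+2(a-b)q}$ tends $p$-adically to $\tilde c(i-2a)$, since $2m\mid2q$
and $q\to0$. As $\sum_{b<a}(-1)^b\binom kb=(-1)^{a-1}\binom{k-1}{a-1}$,
equation \eqref{tilde} shows that these terms contribute $\tilde e(i-2)$ in the
limit. For $i\ge3$ this is $e_{i-2}$, so the whole sum tends to $e_i$. \qed

\end{document}
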